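\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}

\begin{document}

\title[Incomplete eigenfunction expansions]
{Incomplete eigenfunction expansions for strongly elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P10; Secondary 46F05, 47B28, 58J50}
\keywords{Eigenfunction expansions; completeness; non-self-adjoint operators; analytic functions.}

\begin{abstract}
By a classical theorem of Agmon, the root functions of an elliptic operator of
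order $m$ on a compact $n$-dimensional manifold are complete if its principal
symbol lies in a sector of opening less than $m\pi/n$. In this paper we show that
this angle is optimal. For every larger angle we construct a differential operator
on the torus, with analytic coefficients and simple positive spectrum, whose
eigenfunctions span a subspace of infinite codimension. In particular, strong
ellipticity of a second order operator guarantees completeness only in dimensions
one and two. For the operators constructed here, the eigenfunction coefficients
characterise neither analytic functions nor any Komatsu class, in contrast with
the theorems of Seeley and of Dasgupta and Ruzhansky for positive operators.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed analytic manifold of dimension $n$, and let $E$ be an elliptic
differential operator of order $m$ on $X$ with analytic coefficients. When $E$ is
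positive, it has an orthonormal basis of eigenfunctions $\psi_j$ with eigenvalues
$\lambda_j$, and the regularity of a function can be read off from its coefficients.
Seeley \cite{See69} proved that $f$ is analytic exactly when
$$
|(f,\psi_j)|\leq C\exp(-c\lambda_j^{1/m})
$$
for some $C,c>0$. Dasgupta and Ruzhansky \cite{DR16} obtained the corresponding
description of Gevrey and Komatsu classes and of their ultradistributions.

Our purpose is to find out how far one can move away from positive operators before
the coefficients cease to determine the function. This is the completeness problem
for non-self-adjoint elliptic operators. Every theory of eigenfunction expansions
rests on it. For instance, the Fourier analysis for non-self-adjoint operators of
Ruzhansky and Tokmagambetov \cite{RT16} takes the basis property as a hypothesis.

Keldysh \cite{Kel51} proved completeness for weak perturbations of self-adjoint
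operators. Agmon \cite{Agm62} proved it under a condition on rays of minimal growth
of the resolvent. On a closed manifold, his condition holds when the principal symbol
lies in a sector of opening less than $m\pi/n$; see the survey \cite{Agr94}. This
covers all strongly elliptic operators if $n\leq m$, but not those of second order in
dimension three.

For abstract operators the analogous angle cannot be enlarged, as the Volterra
operators of fractional integration show; see \cite{GK69} for this theory. For
differential operators it has not been clear whether the angle reflects more than the
method of proof, and completeness beyond it is known in special cases, see e.g.\
Tumanov \cite{Tum21}. Elliptic operators with empty spectrum or incomplete
eigenfunctions were found by Seeley \cite{See86} and by Agranovich and Markus
\cite{AM89}. As far as we know, however, no strongly elliptic differential operator
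on a closed manifold with incomplete root functions was known.

We show that $m\pi/n$ is the exact threshold, for every order and dimension in which
the question arises, and even for analytic coefficients. As a consequence we obtain
a parabolic equation on $\T^3$ with time-independent analytic coefficients that has a
non-zero solution decaying faster than every exponential. Such solutions were known
for bounded time-dependent complex potentials from the work of Meshkov \cite{Mes92}.
We also obtain incomplete Dirichlet problems in bounded domains of $\R^d$, $d\geq4$.

Our operators are triangular in the Fourier basis, as are the one-dimensional
operators of Gasymov \cite{Gas80}. The possibility that a triangular compact operator
is complete while its adjoint is not goes back to Hamburger \cite{Ham51}; see also
\cite{DFP79}. The difficulty for a differential operator is that its matrix couples
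mainly neighbouring frequencies. This suggests that an eigenfunction of frequency $R$
can be amplified by at most $e^{CR}$, the type of growth found in one dimension by
Davies and Kuijlaars \cite{DK04}, whereas incompleteness calls for $e^{CR^n}$. We order
$\Z^n$ by an irrational linear form. A small analytic perturbation can then join about
$R^{n-1}$ rows of the lattice into one chain, each row contributing a factor $e^{cR}$.
Cancellations are excluded by choosing the perturbation at random. Random lower order
terms have been used before, with a different aim, to obtain Weyl asymptotics
\cite{BS10}.

The results are stated in Section \ref{SEC:results}. In Section \ref{SEC:operators} we
introduce the operators and compute their eigenfunctions. Section \ref{SEC:growth}
contains upper and lower bounds for the Fourier coefficients of these eigenfunctions,
and in Section \ref{SEC:proofs} we deduce the results from them.

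We write $\T=\R/2\pi\Z$, with the normalised measure, and $D=-i\nabla$. The letters
$C$ and $c$ stand for positive constants that may change from line to line.

\section{Formulation of results}
\label{SEC:results}

All operators are scalar, with complex coefficients. An elliptic operator of order $m$
is regarded as an operator in $L^2(X)$ with domain $H^m(X)$. It is \emph{strongly
elliptic} if its principal symbol has positive real part off the zero section.

\begin{defi}
A \emph{root function} of $E$ is a non-zero solution of $(E-\lambda)^ku=0$ for some
$\lambda\in\mathbb C$ and $k\geq1$. We call $E$ \emph{complete} if its root functions
span a dense subspace of $L^2$.
\end{defi}

We first recall the positive result.

\begin{theorem}[Agmon \cite{Agm62}; see also \cite{Agr94}]\label{THM:Agmon}
Let $E$ be an elliptic differential operator of order $m$ with smooth coefficients on a
closed manifold of dimension $n$. If its principal symbol takes values in a closed sector
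with vertex $0$ and opening less than $\min\{m\pi/n,2\pi\}$, then $E$ is complete.
\end{theorem}

For $n\geq2$, an elliptic symbol of odd order takes values on every ray, so only even
orders are of interest. The following is our main result. We denote the points of
$\T^n$ by $(x,y)\in\T^{n-1}\times\T$.

\begin{theorem}\label{THM:main}
Let $n\geq2$, let $m\geq2$ be even, and let $m\pi/n<\theta<2\pi$. There is a differential
operator $E$ of order $m$ on $\T^n$ with real-analytic coefficients such that
\begin{itemize}
\item[(i)] its principal symbol is $\mu(y)|\xi|^m$, where $\mu$ has no zeros and
$|\arg\mu|<\theta/2$;
\item[(ii)] its spectrum consists of positive, algebraically simple eigenvalues;
\item[(iii)] the closed span of its eigenfunctions has infinite codimension in $L^2(\T^n)$.
\end{itemize}
With $\mu$ kept fixed, the coefficients of $E-\mu(y)(-\Delta)^{m/2}$ can be made
arbitrarily small in the supremum norm.
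\end{theorem}

\begin{remark}
(1) The operator $\mu(y)(-\Delta)^{m/2}$ is complete, by separation of variables and
Theorem \ref{THM:Agmon} with $n=1$. Thus completeness is destroyed by arbitrarily small
terms of lower order.

(2) We do not settle the borderline case of a sector of opening exactly $m\pi/n$.
\end{remark}

For strongly elliptic operators the two theorems give a full answer on closed manifolds.

\begin{corollary}\label{COR:strong}
Let $m\geq2$ be even.
\begin{itemize}
\item[(i)] All strongly elliptic operators of order $m$ on closed $n$-dimensional
manifolds are complete if and only if $n\leq m$.
\item[(ii)] If $n>m$, there is a strongly elliptic operator $E$ of order $m$ on $\T^n$
with analytic coefficients for which $\partial_tu+Eu=0$ has a non-zero solution with
$\|u(t)\|_{L^2}=O(e^{-Nt})$ as $t\to+\infty$, for every $N$.
\item[(iii)] If $d\geq4$, there are a bounded domain in $\R^d$ with analytic boundary and
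a strongly elliptic second order operator, with coefficients analytic up to the boundary,
whose Dirichlet realisation is not complete.
\end{itemize}
\end{corollary}

We now return to the characterisation of function spaces. Whether a function is analytic
can be tested on the powers of any analytic elliptic operator \cite{KN62}, and this does
not require positivity. It is the passage from powers to eigenfunction coefficients that
breaks down.

\begin{corollary}\label{COR:classes}
The operator $E$ in Theorem \ref{THM:main} can be chosen so that there are a non-zero
real-analytic function $f_1$ and a function $f_2\in L^2\setminus H^1$, both orthogonal to
all its eigenfunctions $\psi_j$. Hence no condition on the coefficients $(f,\psi_j)$
characterises the analytic functions, $C^\infty(\T^n)$, or any Gevrey or Komatsu class of
smooth functions.
\end{corollary}

Below the critical angle the coefficients do determine the function. Nevertheless, for
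every positive angle the terms of the expansion of an analytic function may be very large.

\begin{theorem}\label{THM:small}
Let $n\geq2$, let $m\geq2$ be even, and let $0<\theta<2\pi$. There are a differential operator
on $\T^n$ with real-analytic coefficients and properties {\rm (i)} and {\rm (ii)} of Theorem
\ref{THM:main}, a constant $c>0$, and a real-analytic function $f$, such that the Riesz
projections $\Pi_j$ at the eigenvalues $\lambda_j$ satisfy
$$
\limsup_{\lambda_j\to\infty}\ \exp(-c\lambda_j^{n/m})\,\|\Pi_jf\|_{L^2}=\infty .
$$
\end{theorem}

\section{Triangular operators}
\label{SEC:operators}

We fix $n\geq2$, an even $m\geq2$, and a number $\beta$ with
\begin{equation}\label{EQ:beta}
0<\beta<\min\Big\{2,\frac m{n-1}\Big\},\qquad\textrm{and we put}\quad
\gamma:=n-\frac m\beta<1 .
\end{equation}
From now on $C,c,C_1,c_1,\ldots$ depend only on $n,m,\beta$. The constants implied by
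$O(\cdot)$ and the meaning of `large' may depend also on the parameters
$r,\varepsilon,\delta,\alpha,A,K$ introduced below. They do not depend on the sequence $p$
unless this is stated.

We write $\kappa=(k,\eta)\in\Z^{n-1}\times\Z$ and $e_\kappa=e^{i(k\cdot x+\eta y)}$, and
$\widehat u(\kappa)=(u,e_\kappa)$. The points with a given $k$ form the \emph{row} $k$.
Choose a unit vector $\omega\in\R^{n-1}$ such that
\begin{equation}\label{EQ:omega}
|\omega\cdot k|\geq c|k|^{2-n}\quad\textrm{for all } k\in\Z^{n-1}\setminus\{0\}.
\end{equation}
One can normalise $(1,\zeta,\ldots,\zeta^{n-2})$ with $\zeta=2^{1/(n-1)}$, because the product
of the conjugates of a non-zero algebraic integer has modulus at least $1$. We call
$h(\kappa):=\omega\cdot k$ the \emph{height} of $\kappa$. We order $\Z^n$ by the height, and
each row by $\eta$. This is a total order, which we denote by $\prec$.

Let $r,\varepsilon,\delta\in(0,1)$. Choose $\alpha\in\R^n$ with $|\alpha|\leq\delta$ such that
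$|v|^{n+1}\operatorname{dist}(2\alpha\cdot v,\Z)$ is bounded below by a positive number for
$v\in\Z^n\setminus\{0\}$. Almost every $\alpha$ has this property. Put
$$
L:=|D+\alpha|^m,\qquad \rho_\kappa:=|\kappa+\alpha|,\qquad\lambda_\kappa:=\rho_\kappa^m ,
$$
so that $Le_\kappa=\lambda_\kappa e_\kappa$. Since
$\rho_\kappa^2-\rho_j^2\in 2\alpha\cdot(\kappa-j)+\Z$, the numbers $\lambda_\kappa$ are
distinct, and they are positive. Next let
$$
\mu(y):=(1-re^{iy})^\beta,\qquad
\frac1{\mu(y)}=1+\sum_{l\geq1}a_le^{ily},\qquad
a_l=r^l\,\frac{\beta(\beta+1)\cdots(\beta+l-1)}{l!}.
$$
Then $|\arg\mu|<\beta\pi/2$ and $a_l\geq cr^ll^{\beta-1}$. Finally, for real numbers
$p_{v,\sigma}\in[-1,1]$ we set
\begin{equation}\label{EQ:E}
E:=\mu(y)(L-W),\qquad
W:=\delta\sum_{\substack{v\in\Z^n\\ h(v)>0}}\ \sum_{|\sigma|\leq m-1}
p_{v,\sigma}\,e^{-\varepsilon|v|}\,e_v\,D^\sigma .
\end{equation}
This operator has real-analytic coefficients and principal symbol $\mu(y)|\xi|^m$. The sequence
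$p=(p_{v,\sigma})$ ranges over an infinite cube, to which we give the product of the uniform
probability measures.

\begin{lemma}\label{LEM:product}
If $R$ is large and $\rho_j\leq R$, then
$$
\prod_{\kappa\neq j,\ \rho_\kappa\leq R}\frac{R^m}{|\lambda_\kappa-\lambda_j|}\leq e^{CR^n}.
$$
\end{lemma}

\begin{proof}
We have $|\lambda_\kappa-\lambda_j|\geq|\rho_\kappa-\rho_j|^m$, and
$|\rho_\kappa-\rho_j|^{-1}=O(R^{n+2})$ by the choice of $\alpha$. For $t\geq1$, at most
$CtR^{n-1}$ of the points satisfy $|\rho_\kappa-\rho_j|\leq t$. Those with
$|\rho_\kappa-\rho_j|\leq1$ therefore contribute $O(R^{n-1}\log R)$ to the logarithm of the
product. The others contribute at most $C\sum tR^{n-1}\log(4R/t)\leq CR^n$, the sum being over
dyadic $t\leq2R$.
\end{proof}

For $z\in\mathbb C$ we have
$$
E-z=\mu\,(L-z-N_z),\qquad N_z:=W+z(\mu^{-1}-1).
$$
The matrix element $N_z(\kappa,\kappa')=(N_ze_{\kappa'},e_\kappa)$ vanishes unless
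$\kappa'\prec\kappa$. In that case there are two possibilities.
\begin{itemize}
\item $\kappa=\kappa'+(0,l)$ with $l\geq1$. We call this a \emph{row step} of length $l$. Here
$N_z(\kappa,\kappa')=za_l$.
\item $\kappa=\kappa'+v$ with $h(v)>0$. We call this a \emph{jump} of length $|v|$. Here
$N_z(\kappa,\kappa')=\delta e^{-\varepsilon|v|}\sum_\sigma p_{v,\sigma}(\kappa')^\sigma$, so that
\begin{equation}\label{EQ:jump}
|N_z(\kappa,\kappa')|\leq Ce^{-\varepsilon|v|}(1+|v|)^{m-1}(1+|\kappa|)^{m-1}.
\end{equation}
\end{itemize}
A \emph{path} is a finite sequence $P=(\kappa_0\prec\kappa_1\prec\cdots\prec\kappa_s)$, $s\geq0$.
We write $\ell(P)$ for the sum of the lengths of its jumps, and define its weight by
$$
w(P,z):=\prod_{i=1}^s\frac{N_z(\kappa_i,\kappa_{i-1})}{\lambda_{\kappa_i}-z}.
$$
We will repeatedly use the fact that a path visits each point at most once.

\begin{lemma}\label{LEM:spectrum}
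The spectrum of $E$ consists of the algebraically simple eigenvalues $\lambda_j$, $j\in\Z^n$.
The eigenfunction $\psi_j$ belonging to $\lambda_j$ can be normalised so that
\begin{equation}\label{EQ:psi}
\widehat\psi_j(\kappa)=\sum_{P:\,j\to\kappa}w(P,\lambda_j),
\end{equation}
where the sum over the paths from $j$ to $\kappa$ converges absolutely. In particular,
$\widehat\psi_j(j)=1$. The matrix of $(E-z)^{-1}$ is triangular for $\prec$, with diagonal
entries $(\lambda_\kappa-z)^{-1}$.
\end{lemma}

\begin{proof}
Let $z$ be different from all $\lambda_\kappa$, and let $B=(L-z)^{-1}N_z$. By \eqref{EQ:jump},
$|B(\kappa,\kappa')|\leq\tau(\kappa)\varphi(\kappa-\kappa')$, where $\varphi\geq0$,
$\sum\varphi=1/2$, and $\tau(\kappa)\to0$ as $|\kappa|\to\infty$. So the sum of $|w(P,z)|$ over
the paths with $s$ steps from $\kappa'$ to $\kappa$ is at most
$$
\varphi^{*s}(\kappa-\kappa')\prod_{\kappa''\in\Z^n}\max\{1,\tau(\kappa'')\},
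$$
and only finitely many factors of the product differ from $1$. Hence $\sum B^s$ converges in the
operator norm of $L^2$. Since $B$ gains one derivative, $E-z:H^m\to L^2$ is invertible, with
$$
(E-z)^{-1}=\sum_{s\geq0}B^s(L-z)^{-1}\mu^{-1}.
$$
This gives the last assertion.

In the expansion of $\sum B^s(L-z)^{-1}$ over paths, each term contains the factor
$(\lambda_j-z)^{-1}$ at most once, and the estimates for all other factors are uniform near
$z=\lambda_j$. So the resolvent has a simple pole at $\lambda_j$. Cutting the paths through $j$
at this point, we see that the residue has rank one and that its range is spanned by the function
\eqref{EQ:psi}.
\end{proof}

In the next lemma it is important that the constant does not depend on $r$.

\begin{lemma}\label{LEM:resolvent}
For large $\Lambda>0$ we have $\|(E+\Lambda)^{-1}\|\leq C/\Lambda$.
\end{lemma}

\begin{proof}
Since $\beta<2$, both $|1+\zeta|^{-1}$ and $|\zeta|\,|1+\zeta|^{-1}$ are bounded by a constant
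$C_0$ in the sector $|\arg\zeta|\leq\beta\pi/2$. Take smooth real functions $\chi_i(y)$ with
$\sum\chi_i^2=1$, and values $\mu_i$ of $\mu$, such that $|\mu-\mu_i|\leq|\mu_i|/(4C_0)$ on the
support of $\chi_i$. The operator $Q=\sum\chi_i(\mu_iL+\Lambda)^{-1}\chi_i$ has norm at most
$C_0/\Lambda$, and
$$
(E+\Lambda)Q=I+\sum_i(\mu-\mu_i)\chi_iL(\mu_iL+\Lambda)^{-1}\chi_i+O(\Lambda^{-1/m}).
$$
The last term comes from $W$ and from the commutators $[L,\chi_i]$, which have order at most
$m-1$. The sum has norm at most $1/4$, and the lemma follows.
\end{proof}

\section{Growth of the eigenfunctions}
\label{SEC:growth}

We show that when $\gamma>0$ and $r$ is close to $1$, the Fourier coefficients of $\psi_j$ up to
height $H$ reach a size whose logarithm is comparable to $\rho_j^{m/\beta}H^\gamma$, for $H/\rho_j$
in a prescribed bounded range. We begin with the upper bound, which holds for all $p$. Put
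$g(s):=\int_0^s(1+t)^{\gamma-1}dt$.

\begin{proposition}\label{PROP:upper}
Let $R=\rho_j$ be large, let $H\geq R$, and let $h(b)\leq H$. Then
\begin{equation}\label{EQ:upper}
\sum_{P:\,j\to b}|w(P,\lambda_j)|\,e^{\varepsilon\ell(P)/2}\leq\exp\big(CR^ng(H/R)\big).
\end{equation}
In particular, if $\gamma>0$ then
\begin{equation}\label{EQ:upper2}
|\widehat\psi_j(b)|\leq\exp\big(C_1R^{m/\beta}H^\gamma\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $q(\kappa):=(1+\rho_\kappa/R)^{-m}$. For $\kappa\neq j$ let
$Y(\kappa):=(2R)^m/|\lambda_\kappa-\lambda_j|$ if $\rho_\kappa\leq2R$, and $Y(\kappa):=1$
otherwise. Then
$$
Y\geq1,\qquad \frac1{|\lambda_\kappa-\lambda_j|}\leq\frac{CY(\kappa)}{(R+\rho_\kappa)^m},\qquad
\prod_{\kappa\neq j}Y(\kappa)\leq e^{CR^n},
$$
the last inequality by Lemma \ref{LEM:product}. We remove the factors $Y$ from all paths, at the
total cost $e^{CR^n}$. After this, a row step of length $l$ ending at $\kappa$ contributes at most
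$Cq(\kappa)a_l$. By \eqref{EQ:jump}, a jump by $v$ contributes at most
$CR^{-1}e^{-\varepsilon|v|/2}(1+|v|)^{m-1}$, including its share of $e^{\varepsilon\ell(P)/2}$.
For large $R$, the sum of this quantity over $v$ is at most $1/4$.

Let $t(\kappa):=C_*q(\kappa)^{1/\beta}$, with $C_*$ to be chosen. We say that a row step of length
$l$ ending at $\kappa$ covers the points $\kappa-(0,i)$, $0\leq i<l$, and we multiply its
contribution by $e^{-t(\kappa')}$ for each point $\kappa'$ that it covers. The row steps of a path
cover disjoint sets, all contained in the slab $|h|\leq2H$. The cost of this modification is
therefore at most the exponential of
$$
\sum_{|h(\kappa)|\leq2H}t(\kappa)\leq
CC_*R^n\int_{|\xi_1|\leq3H/R}(1+|\xi|)^{-m/\beta}d\xi\leq CC_*R^ng(H/R).
$$
Here we have integrated in $\xi_2,\ldots,\xi_n$, using $m/\beta>n-1$.

If $l\leq R$, then $t\geq s:=2^{-m/\beta}t(\kappa)$ at all the covered points. The function
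$s^\beta\big((1-e^{-s})^{-\beta}-1\big)$ is bounded on $(0,\infty)$. So the modified contributions
of these row steps ending at $\kappa$ add up to at most
$$
Cq(\kappa)\sum_{l\geq1}a_le^{-ls}\leq Cq(\kappa)\big((1-e^{-s})^{-\beta}-1\big)
\leq Cq(\kappa)s^{-\beta}\leq CC_*^{-\beta}.
$$
We fix $C_*$ so that this is at most $1/8$. The row steps with $l>R$ contribute at most
$C\sum_{l>R}a_l\leq1/8$ when $R$ is large.

Thus the modified contributions of all steps ending at any given point add up to at most $1/2$.
The modified weights of the paths ending at $b$ then add up to at most $2$, which proves
\eqref{EQ:upper}. If $\gamma>0$ then $g(s)\leq Cs^\gamma$ for $s\geq1$, and \eqref{EQ:upper2}
follows.
\end{proof}

For the lower bound we divide the spectrum into shells. Given $A\geq2$ and $K\geq10$, put
$$
R_\nu:=A^\nu,\qquad H_\nu:=KR_\nu,\qquad J_\nu:=\{j\in\Z^n:\ R_{\nu-1}<\rho_j\leq R_\nu\}.
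$$
For a large $\nu$, let $k^0,\ldots,k^M$ be all the points $k\in\Z^{n-1}$ with
$$
\tfrac23H_\nu\leq\omega\cdot k\leq H_\nu,\qquad |k|\leq2H_\nu,
$$
listed by increasing height. Then $cH_\nu^{n-1}\leq M\leq CH_\nu^{n-1}$. We set $b_\nu:=(k^M,0)$.

\begin{proposition}\label{PROP:lower}
There is $c_1>0$ with the following property. Given $A$ and $K$, one can choose $r$ and
$\varepsilon$ so that, for all $\delta$ and $\alpha$ as above and for almost every $p$,
\begin{equation}\label{EQ:lower}
|\widehat\psi_j(b_\nu)|\geq\exp\big(c_1\rho_j^{m/\beta}H_\nu^\gamma\big)
\quad\textrm{for all } j\in J_\nu,
\end{equation}
once $\nu$ is large enough, depending on $p$.
\end{proposition}

We will use the Remez inequality of Brudnyi and Ganzburg \cite{BG73}. If $\mathcal K\subset\R^d$
is a convex body, $\Omega\subset\mathcal K$ has positive measure, and $Q$ is a real polynomial of
degree at most $s$, then
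\begin{equation}\label{EQ:Remez}
\sup_{\mathcal K}|Q|\leq\Big(\frac{4d\,|\mathcal K|}{|\Omega|}\Big)^s\sup_\Omega|Q|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{PROP:lower}]
Let $j=(j',j_n)\in J_\nu$ with $\nu$ large. We write $R=\rho_j$, $H=H_\nu$ and $b=b_\nu$, so that
$K\leq H/R\leq KA$. In Steps 1--3 we find one sequence $p^*$, depending on $j$, for which
$\widehat\psi_j(b)$ is large. In Step 4 we pass from $p^*$ to almost every $p$.

\medskip
\textbf{Step 1. The row of $j$.} The function
$$
\Psi(y):=\sum_{\eta\geq j_n}\widehat\psi_j(j',\eta)e^{i\eta y}
$$
does not depend on $p$, since a path that jumps never returns to its row. It is holomorphic for
$\operatorname{Im}y>0$ and, with $\alpha=(\alpha',\alpha_n)$, it solves
$$
\big(|j'+\alpha'|^2+(D_y+\alpha_n)^2\big)^{m/2}\Psi=\lambda_j\mu^{-1}\Psi .
$$
So the vector $(R^{-d}D_y^d\Psi)_{0\leq d<m}$ solves a first order linear system with
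coefficients $O(R)$. On the line $\operatorname{Im}y=\varepsilon$, the Fourier coefficient of
$\Psi$ with index $j_n$ equals $e^{-\varepsilon j_n}$. By Gronwall's inequality along this line,
there is $d\in\{0,\ldots,m-1\}$ such that
\begin{equation}\label{EQ:row}
\Big|\sum_\eta\widehat\psi_j(j',\eta)\,\eta^de^{-\varepsilon\eta}\Big|
=|D_y^d\Psi(i\varepsilon)|\geq e^{-O(R)}.
\end{equation}

\textbf{Step 2. A perturbation without cancellations.} Let $S=C'H^n$, with a constant
$C'=C'(n)$ specified below. Consider $W^*=W_0+W_1$, where
\begin{align*}
W_0&:=\tau_0\sum_{h(v)>0,\ |v|\leq5H}e_v\;\omega\cdot(D_x-j'),&
\tau_0&:=\frac{\delta e^{-5\varepsilon H}}{2H},\\
W_1&:=\tau_1\sum_{s\in\Z,\ s\leq S}e^{\varepsilon s}\,e_{(k^0-j',\,s)}\,D_y^d,&
\tau_1&:=\frac{\delta e^{-3\varepsilon H-2\varepsilon S}}{2}.
\end{align*}
Each of $W_0$ and $W_1$ has the form \eqref{EQ:E} with parameters of modulus at most $1/2$. Hence
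$W^*$ corresponds to a point $p^*$ of the cube.

In \eqref{EQ:psi}, split the weight of every jump into its $W_0$ and $W_1$ parts. The operator
$W_0$ vanishes on the row $j'$, so the first jump of a path from $j$ to $b$ comes from $W_1$ and
lands in the row $k^0$. A second jump from $W_1$ would lead to a height of at least
$2\omega\cdot k^0-h(j)\geq\frac43H-R-1>H$, and so cannot occur. For $p=p^*$ we thus have
$$
\widehat\psi_j(b)=\tau_1\sum_\eta\sum_{s\leq S}
\widehat\psi_j(j',\eta)\,\eta^de^{\varepsilon s}\,\Phi(\eta+s),
$$
where
$$
\Phi(\eta'):=\frac1{\lambda_{(k^0,\eta')}-\lambda_j}\sum_{P:\,(k^0,\eta')\to b}w(P,\lambda_j),
$$
and the weights in $\Phi$ are computed with $W=W_0$. The function $\Phi$ is bounded, by the
estimate in the proof of Lemma \ref{LEM:spectrum}.

All points $\kappa=(k,\eta)$ on the paths in $\Phi$ have height at least $\frac23H$. They satisfy
$\lambda_\kappa>\lambda_j$ and $\omega\cdot(k-j')\geq1$. Therefore \emph{all terms of $\Phi$ are
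non-negative}.

By \eqref{EQ:omega}, each jump from $W_0$ raises the height by at least $cH^{2-n}$. So these paths
have at most $CH^{n-1}$ jumps, each of which lowers $\eta$ by at most $5H$. It follows that
$\Phi(\eta')=0$ for $\eta'>CH^n$. Since $\eta\geq j_n\geq-H$, we can choose $C'$ so that the
restriction $s\leq S$ is vacuous. The double sum then factorises:
\begin{equation}\label{EQ:factor}
|\widehat\psi_j(b)|=\tau_1|D_y^d\Psi(i\varepsilon)|\sum_{\eta'}\Phi(\eta')e^{\varepsilon\eta'}
\geq\tau_1e^{-O(R)}\,\Phi(0).
\end{equation}

\textbf{Step 3. A chain through all the rows.} We have
$\sum_{l\leq l_0}a_l\geq cr^{l_0}l_0^\beta$. Hence there is a positive integer
$l_0\leq C(H/R)^{m/\beta}$ such that
\begin{equation}\label{EQ:l0}
\frac{R^m}{(3H)^m}\sum_{l=1}^{l_0}a_l\geq e,\qquad\textrm{provided that } r^{l_0}\geq\tfrac12.
\end{equation}
Since $H/R\leq KA$, we can fix $r<1$, depending only on $A,K,n,m,\beta$, so that the proviso
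always holds. Put $N_0:=\lfloor H/l_0\rfloor$.

In $\Phi(0)$ we keep only the following paths. For $i=0,\ldots,M-1$, the path starts from
$(k^i,0)$, makes $N_0$ row steps of lengths at most $l_0$, and then jumps to $(k^{i+1},0)$. These
jumps have length less than $5H$, and all the points visited satisfy $\rho_\kappa\leq3H$. By
\eqref{EQ:l0}, summation over the lengths of the row steps gives a factor of at least $e^{N_0}$ in
each row. Each jump gives a factor of at least $\tau_0(3H)^{-m}$. Therefore
$$
\Phi(0)\geq(3H)^{-m}\big(e^{N_0}\tau_0(3H)^{-m}\big)^M .
$$
As $MN_0\geq cH^n(R/H)^{m/\beta}$, we obtain from \eqref{EQ:factor} that
$$
\log|\widehat\psi_j(b)|\geq cH^n(R/H)^{m/\beta}-C\varepsilon H^n-O(H^{n-1}\log H).
$$
We fix $\varepsilon$ as a small multiple of $(KA)^{-m/\beta}$. Then, for large $\nu$ and $p=p^*$,
\begin{equation}\label{EQ:pstar}
|\widehat\psi_j(b)|\geq\exp\big(2c_1R^{m/\beta}H^\gamma\big),
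\end{equation}
with $c_1$ depending only on $n,m,\beta$.

\medskip
\textbf{Step 4. Almost every $p$.} Let $Q_j(p)$ be the part of the sum \eqref{EQ:psi} for
$\widehat\psi_j(b)$ that comes from the paths with $\ell(P)\leq R^{n+1/2}$. By \eqref{EQ:upper},
\begin{equation}\label{EQ:trunc}
|\widehat\psi_j(b)-Q_j(p)|\leq\exp\big(O(R^n)-\tfrac\varepsilon2R^{n+1/2}\big)\leq1
\quad\textrm{for all } p.
\end{equation}
The function $Q_j$ is a real polynomial in at most $R^C$ of the variables $p_{v,\sigma}$. Its degree
is at most the largest number of jumps in one of its paths. Such a path has at most $R^{n-1/2}$
jumps of length greater than $R$. Each of its other jumps raises the height by at least $cR^{2-n}$,
so there are $O(R^{n-1})$ of those. Hence $\deg Q_j\leq2R^{n-1/2}$.

Suppose that \eqref{EQ:lower} fails for this $j$ with probability at least $R^{-n-1}$. Then
\eqref{EQ:Remez} and \eqref{EQ:trunc} give
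$$
\sup_p|Q_j|\leq\exp\big(CR^{n-1/2}\log R\big)\Big(\exp\big(c_1R^{m/\beta}H^\gamma\big)+1\Big).
$$
Since $R^{m/\beta}H^\gamma=R^n(H/R)^\gamma$ is of order $R^n$, this contradicts \eqref{EQ:pstar} and
\eqref{EQ:trunc} for large $R$. So the probability of failure is less than $\rho_j^{-n-1}$. These
numbers are summable over $j\in\Z^n$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Proofs of the results}
\label{SEC:proofs}

To prove incompleteness we build a functional that annihilates the eigenfunctions one shell at a
time. The correction needed for the shell $J_\nu$ costs a factor $e^{CR_\nu^n}$. This is paid for
by the growth of $\widehat\psi_j$ between the heights $H_{\nu-1}$ and $H_\nu$. That growth can be
made as strong as we please when $\gamma>0$, which is to say when $\beta\pi>m\pi/n$.

\begin{proof}[Proof of Theorem \ref{THM:main}]
Choose $\beta$ with
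$$
\frac mn<\beta<\min\Big\{\frac\theta\pi,\frac m{n-1}\Big\}.
$$
Then \eqref{EQ:beta} holds and $\gamma>0$. Every operator \eqref{EQ:E} has property (i), and it has
property (ii) by Lemma \ref{LEM:spectrum}.

\medskip
\textbf{Interpolating functions.} Let $\Lambda=R_\nu^m$. For $j\in J_\nu$ define the rational
functions
$$
F_j(z):=\prod_{\kappa\neq j,\ \rho_\kappa\leq R_\nu}
\frac{(z-\lambda_\kappa)(\lambda_j+\Lambda)}{(z+\Lambda)(\lambda_j-\lambda_\kappa)},\qquad
Z_\nu(z):=\prod_{\rho_\kappa\leq R_\nu}\frac{z-\lambda_\kappa}{z+\Lambda}.
$$
Thus $F_j(\lambda_j)=1$, and $F_j$ vanishes at all other eigenvalues not exceeding $\Lambda$. By
Lemma \ref{LEM:resolvent}, each operator
$$
(E-\lambda_\kappa)(E+\Lambda)^{-1}=I-(\lambda_\kappa+\Lambda)(E+\Lambda)^{-1}
$$
occurring here has norm at most $C$ when $\nu$ is large. There are at most $CR_\nu^n$ factors in
each product. Also $\lambda_{b_\nu}\geq3\Lambda$, so every factor of $Z_\nu(\lambda_{b_\nu})$ is at
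least $1/2$. Using Lemma \ref{LEM:product}, we find $C_2$, depending only on $n,m,\beta$, such that
for large $\nu$
\begin{equation}\label{EQ:cost}
\sum_{j\in J_\nu}\|F_j(E)\|\leq e^{C_2R_\nu^n},\qquad
\|Z_\nu(E)\|\leq e^{C_2R_\nu^n},\qquad
Z_\nu(\lambda_{b_\nu})\geq e^{-C_2R_\nu^n}.
\end{equation}

\textbf{Choice of the parameters.} First take $A\geq2$ so that $C_1A^{-\gamma}\leq c_1/2$. Then take
$K\geq\max\{A,10\}$ so that
$$
\tfrac12c_1A^{-m/\beta}K^\gamma\geq4C_2 .
$$
Next take $r$ and $\varepsilon$ from Proposition \ref{PROP:lower}. The number $\delta$ is arbitrary,
which gives the last assertion of the theorem. Finally fix $\alpha$, and fix $p$ for which
\eqref{EQ:lower} holds.

Let $j\in J_\nu$ and $\nu'<\nu$, with $\nu'$ large. Then $h(b_{\nu'})\leq H_{\nu-1}=H_\nu/A$ and
$H_{\nu-1}\geq\rho_j$. So \eqref{EQ:upper2} and \eqref{EQ:lower}, together with
$\rho_j>R_\nu/A$, give
\begin{equation}\label{EQ:ratio}
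\frac{|\widehat\psi_j(b_{\nu'})|}{|\widehat\psi_j(b_\nu)|}
\leq\exp\big(-\tfrac12c_1\rho_j^{m/\beta}H_\nu^\gamma\big)\leq e^{-4C_2R_\nu^n}.
\end{equation}

\textbf{The annihilating functional.} Fix a large $\nu_0$. Put $G_{\nu_0}:=Z_{\nu_0}$, and for
$\nu>\nu_0$ define recursively
$$
G_\nu:=-\sum_{j\in J_\nu}\Big(\sum_{\nu_0\leq\nu'<\nu}G_{\nu'}(\lambda_j)\,
\frac{\widehat\psi_j(b_{\nu'})}{\widehat\psi_j(b_\nu)}\Big)F_j .
$$
The function $G_\nu$ vanishes at $\lambda_j$ whenever $\rho_j\leq R_{\nu-1}$, and $G_{\nu_0}$
vanishes at $\lambda_j$ whenever $\rho_j\leq R_{\nu_0}$. For $j\in J_\nu$ with $\nu>\nu_0$, the term
$G_\nu(\lambda_j)\widehat\psi_j(b_\nu)$ cancels the sum of the preceding terms of the same form.
Hence
\begin{equation}\label{EQ:vanish}
\sum_{\nu\geq\nu_0}G_\nu(\lambda_j)\,\widehat\psi_j(b_\nu)=0\quad\textrm{for every } j\in\Z^n.
\end{equation}
Since $G_{\nu'}(\lambda_j)$ is an eigenvalue of $G_{\nu'}(E)$, its modulus is at most
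$\|G_{\nu'}(E)\|$. So \eqref{EQ:cost} and \eqref{EQ:ratio} imply
$$
\|G_\nu(E)\|\leq e^{-3C_2R_\nu^n}\sum_{\nu_0\leq\nu'<\nu}\|G_{\nu'}(E)\|.
$$
For large $\nu_0$ it follows that
\begin{equation}\label{EQ:tail}
\sum_{\nu>\nu_0}\|G_\nu(E)\|\leq\|Z_{\nu_0}(E)\|
\Big(\prod_{\nu>\nu_0}\big(1+e^{-3C_2R_\nu^n}\big)-1\Big)\leq e^{-2C_2R_{\nu_0}^n}.
\end{equation}
Therefore
$$
\mathcal L(u):=\sum_{\nu\geq\nu_0}\big(G_\nu(E)u,e_{b_\nu}\big)
$$
is a bounded linear functional on $L^2$. By \eqref{EQ:vanish}, $\mathcal L(\psi_j)=0$ for all $j$.
On the other hand, by the triangularity in Lemma \ref{LEM:spectrum}, the first term of
$\mathcal L(e_{b_{\nu_0}})$ equals $Z_{\nu_0}(\lambda_{b_{\nu_0}})$. By \eqref{EQ:cost} and
\eqref{EQ:tail} it exceeds the sum of the moduli of the other terms. So $\mathcal L\neq0$.

We have shown that the closed subspace
$$
\mathcal N:=\{f\in L^2:\ (f,\psi_j)=0\textrm{ for all } j\}
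$$
is non-zero. It is invariant under the resolvent of $E^*$. It contains no eigenfunction of $E^*$,
because $\lambda_j$ is algebraically simple, so that the corresponding eigenfunction of $E^*$ is not
orthogonal to $\psi_j$. Hence $\mathcal N$ is infinite-dimensional, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:strong}]
{\bf (i)} A strongly elliptic symbol on a closed manifold lies in a closed sector of opening less than
$\pi$. If $n\leq m$, Theorem \ref{THM:Agmon} applies. If $n>m$, we use Theorem \ref{THM:main} with
$\theta=\pi$.

{\bf (ii)} For the operator just obtained, $E^*$ is strongly elliptic, and $-E^*$ generates an analytic
semigroup of compact operators which leaves $\mathcal N$ invariant. Suppose that the restriction of
$e^{-E^*}$ to $\mathcal N$ had a non-zero eigenvalue. The eigenspace would be finite-dimensional and
invariant under the resolvent of $E^*$, so it would contain an eigenfunction of $E^*$, which is
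impossible. The restriction therefore has spectral radius zero. For $0\neq f\in\mathcal N$, the function
$u(t)=e^{-tE^*}f$ is the required solution, for the operator $E^*$.

{\bf (iii)} Let $m=2$ and $n=d-1\geq3$, and take $E$ as in (i). The torus $\T^n$ embeds in $\R^{n+1}$ as an
analytic hypersurface: inductively, it is the boundary of a thin tube around $\T^{n-1}\subset\R^n$.
A closed tubular neighbourhood of this hypersurface is analytically diffeomorphic to $\T^n\times[0,\pi]$.
On this product consider the strongly elliptic operator $E-\partial_s^2$, with Dirichlet conditions. It
commutes with the projection onto the functions of the form $u(x,y)\sin s$. Hence, for
$0\neq f\in\mathcal N$, the function $f\sin s$ is orthogonal to all its root functions. Incompleteness is
preserved by the change of variables.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:classes}]
If $\mathcal N$ were contained in $H^1$, its unit ball would be compact by the closed graph theorem and
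Rellich's theorem. This gives $f_2$.

By Lemmas \ref{LEM:spectrum} and \ref{LEM:resolvent}, $E^*$ is invertible and
$\Lambda\|(E^*+\Lambda)^{-1}\|$ is bounded for $\Lambda>0$. Since $1/m\leq1/2$, the operator $-(E^*)^{1/m}$
generates an analytic semigroup \cite{Bal60}. This semigroup is injective and preserves $\mathcal N$. For
$0\neq f\in\mathcal N$, the function $f_1=\exp(-(E^*)^{1/m})f$ is thus a non-zero element of $\mathcal N$, and
$\|(E^*)^kf_1\|\leq B^{k+1}(mk)!$ for some $B$ and all $k$. By the theorem of Kotake and Narasimhan
\cite{KN62}, these inequalities for an analytic elliptic operator of order $m$ imply that $f_1$ is analytic.

Finally, $f_2$ has the same coefficients as the zero function but is not smooth, which proves the last
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:small}]
Take any $\beta<\theta/\pi$ satisfying \eqref{EQ:beta}, and apply Proposition \ref{PROP:lower} with $A=2$ and
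$K=10$. That proposition does not require $\gamma>0$. For $j\in J_\nu$ and large $\nu$ it gives
$|\widehat\psi_j(b_\nu)|\geq\exp(3c\rho_j^n)$, where $|b_\nu|\leq40\rho_j$.

Let $\mathcal A$ be the Hilbert space of analytic functions with
$\sum|\widehat f(\kappa)|^2e^{2|\kappa|}<\infty$. The norm of the functional $f\mapsto(f,\psi_j)$ on
$\mathcal A$ is at least $e^{-|b_\nu|}|\widehat\psi_j(b_\nu)|\geq\exp(2c\rho_j^n)$ for large $\nu$, since
$n\geq2$. By the uniform boundedness principle, there is $f\in\mathcal A$ for which
$\exp(-c\rho_j^n)|(f,\psi_j)|$ is unbounded.

The required operator is $E^*$. If $\Pi_j$ is its Riesz projection at $\lambda_j$, then $\Pi_j^*$ is that of
$E$, and $\Pi_j^*e_j=\psi_j$ by Lemma \ref{LEM:spectrum}. Hence
$\|\Pi_jf\|\geq|(\Pi_jf,e_j)|=|(f,\psi_j)|$, and it remains to note that $\rho_j^n=\lambda_j^{n/m}$.
\end{proof}

\end{document}
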